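\documentclass[11pt]{amsart}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\qq}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Zb}{\overline{\mathbb{Z}}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}

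\title[The Coleman--Greenberg question]{The Coleman--Greenberg question for nebentypus of large order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We fix a weight $k\geq 2$ and a tame level, and consider newforms whose nebentypus has large order at a large prime $p$. We prove that such a form has complex multiplication if and only if all of its $p$-adic Galois representations split at $p$. The proof compares the Hida theories at infinitely many primes.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Coleman's classicality theorem identifies classical and overconvergent forms of weight $k$ in slope less than $k-1$ (\cite{Co}, \cite{Co2}; see \cite{BP} for a treatment in cohomological degrees $0$ and $1$). In slope exactly $k-1$, a classical cusp form can be the image under $\theta^{k-1}=(q\,d/dq)^{k-1}$ of an overconvergent form of weight $2-k$. Coleman observed that this happens for forms with complex multiplication (CM), and asked whether there are other examples \cite[\S7]{Co}. Greenberg asked whether an ordinary newform of weight $k\geq2$ whose $p$-adic Galois representation splits at $p$ must have CM \cite[Question~1]{GV}. By a theorem of Breuil and Emerton \cite{BE}, these are the same question.

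In weight $2$ one has an abelian variety and Serre--Tate theory, and the question was answered by Hida and Zhao \cite{H5}, \cite{Zh}. In higher weight it is open, even if one assumes splitting at \emph{all} the primes above $p$ of the Hecke field. Emerton showed that this last version would follow from a $p$-adic variational Hodge conjecture \cite{Em}. The unconditional results in higher weight that we know of concern one prime $p$ at a time. Ghate and Vatsal proved, under residual hypotheses, that a Hida family without CM has only finitely many split members \cite{GV}; their method does not locate these members. Individual forms have been treated under class group conditions when the residual representation is dihedral \cite{CWE}, \cite{DW}.

In this paper we prove the version considered by Emerton, in every weight and with no residual hypothesis, for all newforms whose nebentypus at $p$ has large order, provided that $p$ is large.

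We now state the results. Fix $N\geq1$ and $k\geq 2$, and view $\Qb$ inside $\mathbb{C}$. Let $p\nmid N$ be an odd prime and let $\chi:\ZZ_p^\times\to\Qb^\times$ be a non-trivial character of conductor $p^c$. We write $\chi_0$ for its tame part, that is, its restriction to $\mu_{p-1}$. Let $\NN_k(\chi)$ be the set of newforms of weight $k$ and level $Mp^c$, with $M\mid N$, whose nebentypus has $p$-part $\chi$. A newform $f$ and an embedding $\iota:\Qb\to\Qb_p$ give a Galois representation $\rho_{f,\iota}$. We say that $f$ is \emph{split at $\iota$} if $\rho_{f,\iota}|_{G_{\qq_p}}$ is a direct sum of two characters.

\begin{thm}\label{thm-main}
Let $\delta>0$. There is a constant $C=C(N,k,\delta)$ with the following property. Suppose that $p>C$ and $[\qq(\chi_0):\qq]\geq\delta p$. Then for every $f\in\NN_k(\chi)$ the following are equivalent:
\begin{enumerate}
\item $f$ is split at every $\iota:\Qb\to\Qb_p$;
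\item for every $\iota:\Qb\to\Qb_p$, the form $\iota f$ is ordinary or lies in the image of $\theta^{k-1}$;
\item $f$ has complex multiplication.
\end{enumerate}
\end{thm}

For instance, if $p$ is large and $(p-1)/2$ is prime, the theorem applies whenever $\chi_0^2\neq1$. In general, letting $\delta$ tend to $0$ covers almost all characters.

\begin{coro}\label{coro-density}
Order by $p$ the pairs $(p,\chi_0)$ consisting of a prime and a character modulo that prime. For a set of pairs of density one, conditions $(1)$, $(2)$ and $(3)$ are equivalent for every $\chi$ with tame part $\chi_0$ and every $f\in\NN_k(\chi)$.
\end{coro}

Much less than condition (1) is needed. Let $\mm$ be the maximal ideal of $\Zb_p$, and define the integer $a(\iota,\chi)\in[1,p-1]$ by
\[\iota\chi(z)\equiv z^{a(\iota,\chi)}\pmod{\mm}.\]
This integer determines the prime of $\qq(\chi)$ induced by $\iota$. There are at least $\delta p$ such primes, and it is enough to look above boundedly many of them.

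\begin{thm}\label{thm-few}
Let $\delta>0$. There is a constant $C=C(N,k,\delta)$ with the following property. Suppose that $p>C$ and $[\qq(\chi_0):\qq]\geq\delta p$. If $f\in\NN_k(\chi)$ is split at every $\iota$ such that $a(\iota,\chi)\leq C$, then $f$ has complex multiplication.
\end{thm}

These results fall short of a full answer to Coleman and Greenberg. They do not cover forms of level prime to $p$, they use splitting at more than one embedding, and we obtain no explicit value for $C$.

The proof starts from a sequence of counterexamples with $p\to\infty$. At an embedding where $a(\iota,\chi)$ is small, either $f$ or its Breuil--Emerton companion lies on a Hida family passing through a form of small weight and level dividing $N$. This bounds the degree of the Hecke field of $f$ over $\qq(\chi)$. By a theorem of Loxton, traces of Hecke eigenvalues are then short sums of roots of unity. Galois conjugation raises these roots of unity to a power $u$, and Hida's control theorem turns $u$ into a weight. In the limit we obtain finite sets $G(u)$ of Tate twists of classical newforms of level dividing $N$, whose traces are given by exact formulas
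\[u\longmapsto\sum_i\pm x_i^u,\qquad x_i\in\Qb^\times.\]
These formulas are continuous in $u$ for every $p$-adic topology, and complex conjugation gives them a symmetry $u\mapsto-u$. The symmetry produces Hida families with infinitely many de Rham points of negative weight, and such families have CM by \cite{GV}.

The idea that small Hecke fields over cyclotomic fields should force CM is due to Hida \cite{H4}. Stubley combined a bound on Hecke fields coming from the ordinarity of Galois conjugates with short sums of roots of unity, in order to pass from weight one to higher weight inside a Hida family \cite{St}. In both works $p$ is fixed, and the argument rests on the rigidity of power series at $p$-power roots of unity. Here $p$ varies and no family is given in advance; it is constructed in Section~\ref{sec-limit}.

\section{Preliminaries}

We may replace $N$ by a multiple, and we assume that $N\geq5$. For $\kappa\geq2$, we write $\NN_\kappa$ for the finite set of newforms of weight $\kappa$ and level dividing $N$. Galois representations are normalized by $\tr\rho_{f,\iota}(\Frob_\ell)=\iota a_\ell(f)$, where $\Frob_\ell$ is an arithmetic Frobenius. The cyclotomic character $\eps$ has Hodge--Tate weight $1$.

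\subsection{Cyclotomic integers}

\begin{lem}\label{lem-loxton}
For every $B>0$ there is an integer $L$ such that, for all $e\geq1$, every $\beta\in\ZZ[\mu_e]$ whose conjugates have absolute value at most $B$ is a sum of at most $L$ elements of $\pm\mu_e$.
\end{lem}

\begin{proof}
By Loxton's theorem \cite{Lo}, $\beta$ is a sum of at most $L=L(B)$ roots of unity. These lie in $\mu_{e'}$ for some multiple $e'$ of $e$. It is enough to find a $\ZZ[\mu_e]$-linear map $\ZZ[\mu_{e'}]\to\ZZ[\mu_e]$ which fixes $1$ and sends $\mu_{e'}$ into $\{0\}\cup\pm\mu_e$. We may assume that $e'=e\ell$ with $\ell$ prime.

If $\ell\mid e$, let $\zeta$ generate $\mu_{e'}$ and take the coefficient of $1$ in the basis $1,\zeta,\ldots,\zeta^{\ell-1}$. If $\ell\nmid e$, let $\zeta$ generate $\mu_\ell$. The module $\ZZ[\mu_{e'}]$ is generated by $1,\zeta,\ldots,\zeta^{\ell-1}$, with the single relation that their sum is zero. We send $1$ to $1$, $\zeta$ to $-1$, and the other generators to $0$.
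\end{proof}

\subsection{Sums of exponentials}\label{sec-exp}

Let $\Sigma$ be a set of primes such that $\sum_{\ell\in\Sigma}1/\ell<\infty$. Let $U$ be the set of integers $u>k$ with no prime factor in $\Sigma$, and put $V=U\cup(-U)$. We give $U$ and $V$ the topology induced from $\Zh$.

\begin{lem}\label{lem-dense}
Every $v\in V$ is the limit in $\Zh$ of a strictly increasing sequence of elements of $U$.
\end{lem}

\begin{proof}
The sum of the reciprocals of the primes in an invertible residue class diverges. We can therefore choose an increasing sequence of primes $\ell_i\notin\Sigma$ with $\ell_i\equiv v/|v|\pmod{i!}$. The sequence $|v|\ell_i$ has the required property.
\end{proof}

\begin{lem}\label{lem-exp}
Let $t(v)=\sum_{i=1}^b\pm x_i^v$ with $x_i\in\Qb_p^\times$.
\begin{enumerate}
\item If $t(U)\subseteq\Zb_p$, then $t\bmod\mm$ is locally constant on $U$.
\item If $t(V)\subseteq\Zb_p$, then $t$ is continuous on $V$.
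\end{enumerate}
\end{lem}

\begin{proof}
Group the terms according to the valuation of $x_i$. This gives a finite sum
\[t(v)=\sum_w\varpi_w^v\,c_w(v),\]
where $\varpi_w$ has valuation $w$, $\varpi_0=1$, and $c_w(v)$ is a signed sum of $v$-th powers of units. Each $c_w$ extends to a continuous function $\Zh\to\Zb_p$.

Assume that $t$ is bounded on $U$. We claim that $c_w$ vanishes on $V$ for all $w<0$. If not, take the least such $w$ for which there is $v\in V$ with $c_w(v)\neq0$, and let $u_i\to v$ be as in Lemma~\ref{lem-dense}. The valuation of $c_w(u_i)$ is eventually constant and $u_i\to+\infty$. Hence the term of index $w$ eventually dominates the others, and $t(u_i)$ is unbounded. This proves the claim. It follows that $t\equiv c_0\pmod\mm$ on $U$, which gives (1).

In case (2) the claim also applies to $v\mapsto t(-v)$. Thus $c_w$ vanishes on $V$ for all $w\neq0$, and $t=c_0$ on $V$.
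\end{proof}

\subsection{Limits of Galois representations}

\begin{lem}\label{lem-sen}
Let $p\nmid N$ be an odd prime and fix $\iota:\Qb\to\Qb_p$. Let $\rho$ and $\rho_1,\rho_2,\ldots$ be Tate twists of the representations attached to newforms of weight at least $2$ and level dividing $N$. Suppose that $\tr\rho_i(\Frob_\ell)\to\tr\rho(\Frob_\ell)$ for each $\ell\nmid Np$. If an integer $h$ is a Hodge--Tate weight of infinitely many $\rho_i$, then it is a Hodge--Tate weight of $\rho$.
\end{lem}

\begin{proof}
There are finitely many systems of Hecke eigenvalues modulo $p$ of level $N$ \cite{Jo}. So $\rho_i$ and $\rho$ have the same residual pseudocharacter for large $i$. The universal ring $R$ for deformations of this pseudocharacter unramified outside $Np$ is Noetherian and topologically generated by traces \cite[\S3]{Ch}. By the Chebotarev theorem, it is topologically generated by the traces of finitely many Frobenius elements. Hence $\rho_i\to\rho$ as points of the rigid generic fibre of $R$.

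Since $\rho$ is irreducible, the universal pseudocharacter comes from an Azumaya algebra near $\rho$ \cite[\S4]{Ch}. The local rings of a rigid space are henselian, so after a finite extension of scalars this algebra splits on an affinoid neighborhood of $\rho$. This neighborhood then carries a family of Galois representations. The Sen polynomial of such a family has analytic coefficients \cite{Sen}, \cite{BC}. It vanishes at $h$ for infinitely many $\rho_i$, and therefore also for $\rho$.
\end{proof}

\section{Hida and Coleman theories at a large prime}

In this section $p\geq5$ is a prime not dividing $N$, and $\iota:\Qb\to\Qb_p$ is an embedding.

\subsection{Ordinary points}

Let $\OO$ be the ring of integers of a sufficiently large finite extension of $\qq_p$, and let $\Lambda=\OO[[\ZZ_p^\times]]$. A \emph{weight} is a continuous character $\nu:\ZZ_p^\times\to\Zb_p^\times$, and an integer $\kappa$ stands for the weight $z\mapsto z^\kappa$. We let $\Lambda_\kappa\simeq\OO[[T]]$ be the factor of $\Lambda$ which parametrizes the weights congruent to $\kappa$ modulo $\mm$.

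For $M\mid N$, let $\bS(M)$ be the module of ordinary $\Lambda$-adic cusp forms of tame level $\Gamma_1(M)$. We use the following results of Hida (\cite{H1}, \cite{H2}, \cite[Chapter~7]{H3}; compare \cite[\S4]{BP}). The module $\bS(M)$ is finite projective. Its specialization in weight $\kappa\geq3$ is the module of ordinary cusp forms of weight $\kappa$ and level $\Gamma_1(M)\cap\Gamma_0(p)$ with coefficients in $\OO$, and all these forms are old at $p$.

Let $\mathbb{T}$ be the $\Lambda$-algebra of endomorphisms of $\bS(N)$ generated by the $T_\ell$ for $\ell\nmid Np$. An \emph{ordinary point of weight $\nu$} is a homomorphism $\mathbb{T}\to\Zb_p$ extending $\nu$. A classical or overconvergent ordinary cuspidal eigenform of level $\Gamma_1(Np^c)$, of weight $\kappa\in\ZZ$ and with nebentypus $\iota\chi$ at $p$ defines an ordinary point of weight $z\mapsto z^\kappa\iota\chi(z)$.

\begin{defi}
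Let $\kappa\geq3$. The prime $p$ is \emph{good for $\kappa$} if, for every $\iota$, the systems $(\iota a_\ell(g)\bmod\mm)_{\ell\nmid Np}$ for $g\in\NN_\kappa$ are pairwise distinct.
\end{defi}

By strong multiplicity one, all but finitely many primes are good for a given $\kappa$.

\begin{lem}\label{lem-hida}
Assume that $p$ is good for $\kappa$. Each $\iota$-ordinary $g\in\NN_\kappa$ lies in a primitive $\Lambda$-adic eigenform $\bg$ with coefficients in $\Lambda_\kappa$. If $\nu$ is congruent to $\kappa$ modulo $\mm$, then every ordinary point of weight $\nu$ is the specialization $\bg_\nu$ for a unique such $g$.
\end{lem}

\begin{proof}
The maximal ideals of $\mathbb{T}\otimes_\Lambda\Lambda_\kappa$ correspond bijectively to the $\iota$-ordinary $g\in\NN_\kappa$. We denote the corresponding localization by a subscript $g$. Let $M$ be the level of $g$ and let $g^*$ be its ordinary $p$-stabilization. The module $\bS(M)_g$ has rank one, so it is generated by a normalized eigenform $\bg$ lifting $g^*$.

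The forms $g^*(q^d)$, for $d\mid N/M$, span the weight $\kappa$ specialization of $\bS(N)_g$ after inverting $p$. Their leading terms $q^d$ are distinct, so they form an $\OO$-basis of it. By Nakayama's lemma, the $\bg(q^d)$ generate $\bS(N)_g$. Therefore $\mathbb{T}_g=\Lambda_\kappa$, with $T_\ell$ corresponding to $a_\ell(\bg)$.
\end{proof}

\subsection{Points of negative weight}

\begin{thm}[{Ghate--Vatsal, \cite[Theorem~3]{GV}}]\label{thm-GV}
Let $\bg$ be a primitive ordinary $\Lambda$-adic eigenform. Assume that its residual representation is absolutely irreducible on the Galois group of the quadratic subfield of $\qq(\mu_p)$, and that the two characters occurring in the restriction of this representation to $G_{\qq_p}$ are distinct. If $\rho_\bg|_{G_{\qq_p}}$ is split, then $\bg$ has CM.
\end{thm}

\begin{prop}\label{prop-negative}
Let $\kappa\geq3$ and let $g\in\NN_\kappa$ be a form without CM. Assume that $p$ is sufficiently large in terms of $N$ and $\kappa$, and that $g$ is $\iota$-ordinary. Then there are only finitely many negative integers $\nu\equiv\kappa\pmod{p-1}$ for which the Galois representation of $\bg_\nu$ is de Rham at $p$.
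\end{prop}

\begin{proof}
We may assume that $p>\kappa$, that $p$ is good for $\kappa$, and, by \cite{Ri}, that the residual image of $\rho_{g,\iota}$ contains a conjugate of $\mathrm{SL}_2(\F_p)$. The hypotheses of Theorem~\ref{thm-GV} then hold, and $\rho_\bg$ takes values in $\mathrm{GL}_2(\Lambda_\kappa)$.

Over the fraction field of $\Lambda_\kappa$, the representation $\rho_\bg|_{G_{\qq_p}}$ has a stable line with unramified quotient \cite{Wi}. Choose $\tau$ in the inertia group with $\eps(\tau)^{\kappa-1}\not\equiv1\pmod p$. The eigenvalues $\det\rho_\bg(\tau)$ and $1$ of $\rho_\bg(\tau)$ are residually distinct, so $\rho_\bg(\tau)$ can be diagonalized over $\Lambda_\kappa$. In the resulting basis
\[\rho_\bg|_{G_{\qq_p}}=\begin{pmatrix}\alpha&b\\0&\beta\end{pmatrix},\]
with $\beta$ unramified. In any specialization, a stable line is an eigenline of $\tau$. So the specialization at $\nu$ is split if and only if $b$ specializes to zero. By Theorem~\ref{thm-GV} we have $b\neq0$. A non-zero element of $\Lambda_\kappa$ has finitely many zeros, and hence only finitely many specializations are split.

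Now let $\nu$ be a negative integer. The specialization $\xi$ of $\alpha/\beta$ is an unramified twist of $\eps^{\nu-1}$. As $\nu-1<0$, the dimension formulas of \cite[\S3]{BK} give $\HH^1_g(\qq_p,\xi)=0$. Thus the specialization at $\nu$ is split whenever it is de Rham.
\end{proof}

\subsection{Descent to small weight}

Let $f\in\NN_k(\chi)$. We have $a_p(f)\overline{a_p(f)}=p^{k-1}$, so the slope of $\iota f$ lies in $[0,k-1]$. By local-global compatibility \cite{Sa}, the space $D_{\mathrm{cris}}(\rho_{f,\iota}^\vee)$ is a line on which Frobenius acts by $\iota a_p(f)$. If $f$ is split at $\iota$, then one of the two characters is crystalline, and the slope is equal to its Hodge--Tate weight. In this case the slope is therefore $0$ or $k-1$.

\begin{thm}[{Breuil--Emerton, \cite[Th\'eor\`eme~1.1.3]{BE}; see also \cite{Be}}]\label{thm-BE}
Let $f\in\NN_k(\chi)$ and assume that $\iota f$ has slope $k-1$, so that the newform attached to $f\otimes\chi^{-1}$ is $\iota$-ordinary. Then $f$ is split at $\iota$ if and only if $\iota f=\theta^{k-1}h$ for an overconvergent form $h$ of weight $2-k$ and tame level $N$.
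\end{thm}

We may take $h$ with the same nebentypus as $\iota f$. Since $\chi\neq1$, the operator $\theta^{k-1}$ is injective on such forms. Thus $h$ is an eigenform, with eigenvalues $\ell^{1-k}\iota a_\ell(f)$ for all primes $\ell\nmid N$, including $\ell=p$. In particular it is ordinary. It is cuspidal because $\rho_{f,\iota}$ is irreducible.

\begin{prop}\label{prop-descent}
Let $a=a(\iota,\chi)$. Assume that $a>k$ and that $p$ is good for $k+a$ and for $2-k+a$. There is an injective map
\[\{f\in\NN_k(\chi)\text{ split at }\iota\}\longrightarrow\{(g,s)\mid s\in\{0,k-1\},\ g\in\NN_{k-2s+a}\}\]
such that, if $f\mapsto(g,s)$, then:
\begin{enumerate}
\item $g$ is $\iota$-ordinary;
\item $\iota a_m(f)\equiv m^s\iota a_m(g)\pmod\mm$ for all $m$ prime to $Np$;
\item if $g$ has CM, so does $f$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $s\in\{0,k-1\}$ be the slope of $\iota f$. The eigenvalues $\ell^{-s}\iota a_\ell(f)$ define an ordinary point of weight $\nu(z)=z^{k-2s}\iota\chi(z)$. Indeed they are those of $\iota f$ if $s=0$, and those of $h$ if $s=k-1$. The weight $\nu$ is congruent to the integer $k-2s+a$, which is at least $3$. By Lemma~\ref{lem-hida}, there is a unique $\iota$-ordinary $g\in\NN_{k-2s+a}$ such that
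\begin{equation}\label{eq-descent}
\iota a_\ell(f)=\ell^s a_\ell(\bg_\nu)\qquad\text{for all }\ell\nmid Np.
\end{equation}
The right hand side depends only on $g$, $s$ and $\chi$, so $f\mapsto(g,s)$ is injective. The representations $\rho_{f,\iota}$ and $\rho_{g,\iota}\otimes\eps^s$ have congruent traces, hence congruent characteristic polynomials. This gives (2).

Suppose that $g$ has CM by $K$. Being ordinary, it lies in a Hida family of theta series of the same tame level \cite[\S7.6]{H3}. By Lemma~\ref{lem-hida} this family is $\bg$. So $a_\ell(\bg)=0$ for all $\ell\nmid Np$ which are inert in $K$, and (3) follows from \eqref{eq-descent}.
\end{proof}

\section{Passing to the limit in $p$}\label{sec-limit}

From now until the end of Section~\ref{sec-second}, we assume that Theorem~\ref{thm-few} fails for some $\delta>0$. For every $n\geq N$ there are then a prime $p_n>n$, a character $\chi_n$ of $\ZZ_{p_n}^\times$ whose tame part has order $e_n$ with $\varphi(e_n)\geq\delta p_n$, and a form without CM in the set
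\[S_n=\{f\in\NN_k(\chi_n)\mid f\text{ is split at every }\iota:\Qb\to\Qb_{p_n}\text{ with }a(\iota,\chi_n)\leq n\}.\]
We will restrict $n$ to infinite subsets several times, without changing notation.

\subsection{The sets $G(u)$}

The integer $(p_n-1)/e_n$ is at most $1/\delta$, so we may assume that it has a constant value $j$. The characters of $\mu_{p_n-1}$ of order $e_n$ form a single Galois orbit. We can therefore choose $\iota_n:\Qb\to\Qb_{p_n}$ with $a(\iota_n,\chi_n)=j$.

By a diagonal argument, we may assume that each prime $\ell$ divides the order of $\chi_n$ either for all large $n$ or for only finitely many $n$. Let $\Sigma$ be the set of primes of the first kind. The primes in a finite subset $\Sigma'\subseteq\Sigma$ divide $e_n$ for large $n$, so that
\[\prod_{\ell\in\Sigma'}\Bigl(1-\frac1\ell\Bigr)\geq\frac{\varphi(e_n)}{e_n}\geq\delta.\]
Hence $\sum_{\ell\in\Sigma}1/\ell<\infty$. We let $U$ and $V$ be the sets attached to $\Sigma$ in Section~\ref{sec-exp}.

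For $u\in U$, let $\GG(u)$ be the finite set of pairs $\gamma=(g,s)$ with $s\in\{0,k-1\}$ and $g\in\NN_{k-2s+ju}$. We call $s$ the \emph{type} of $\gamma$. For $m$ prime to $N$, and for any prime $p\nmid N$ and any $\iota:\Qb\to\Qb_p$, we put
\[a_m(\gamma)=m^sa_m(g),\qquad\rho_{\gamma,\iota}=\rho_{g,\iota}\otimes\eps^s.\]
The representation $\rho_{\gamma,\iota}$ is irreducible and crystalline at $p$. Its Hodge--Tate weights are
\begin{equation}\label{eq-HT}
\{0,\ k-1+ju\}\quad\text{if }s=0,\qquad\qquad\{k-1,\ ju\}\quad\text{if }s=k-1.
\end{equation}
In particular, the type is the only element of $\{0,k-1\}$ which is a Hodge--Tate weight. It follows that the $\rho_{\gamma,\iota}$ for $\gamma\in\GG(u)$ are pairwise non-isomorphic.

For $\sigma\in G_\qq$ we have $\rho_{\sigma f,\iota}=\rho_{f,\iota\sigma}$, so $S_n$ is stable under $\Gal(\Qb/\qq(\chi_n))$. Fix $u\in U$. For large $n$, the integer $u$ is prime to the order of $\chi_n$, and there is $\sigma_u\in G_\qq$ with $\sigma_u\chi_n=\chi_n^u$. The set $\sigma_uS_n\subseteq\NN_k(\chi_n^u)$ does not depend on the choice of $\sigma_u$. For large $n$ we have
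\[a(\iota_n\sigma_u,\chi_n)=a(\iota_n,\chi_n^u)=ju\leq n,\]
so the forms in $\sigma_uS_n$ are split at $\iota_n$. For large $n$, Proposition~\ref{prop-descent} therefore gives an injection
\begin{equation}\label{eq-inj}
\sigma_uS_n\hookrightarrow\GG(u).
\end{equation}
The target is finite and independent of $n$. After a second diagonal argument we may assume that, for each $u\in U$, the image of \eqref{eq-inj} is eventually constant.

\begin{defi}
For $u\in U$, we let $G(u)\subseteq\GG(u)$ be the image of \eqref{eq-inj} for large $n$.
\end{defi}

All the sets $G(u)$ have the same cardinality $r$, namely that of $S_n$ for large $n$.

\subsection{An exact formula for the traces}

Let $\mathbf{m}=(m_1,\ldots,m_d)$ be a tuple of positive integers prime to $N$. We put $|\mathbf{m}|=m_1\cdots m_d$ and
\[t_{\mathbf{m}}(u)=\sum_{\gamma\in G(u)}a_{m_1}(\gamma)\cdots a_{m_d}(\gamma),\qquad t_{\mathbf{m}}(-u)=|\mathbf{m}|^{-ju}\,t_{\mathbf{m}}(u)\qquad(u\in U).\]
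This defines a function $t_{\mathbf{m}}:V\to\Qb$, whose values on $U$ are algebraic integers.

\begin{prop}\label{prop-exact}
There are an integer $b\geq0$, signs $c_1,\ldots,c_b\in\{\pm1\}$ and numbers $x_1,\ldots,x_b\in\Qb^\times$, all depending on $\mathbf{m}$, such that
\[t_{\mathbf{m}}(v)=\sum_{i=1}^bc_ix_i^v\qquad\text{for all }v\in V.\]
\end{prop}

\begin{proof}
Take $n$ so large that $p_n\nmid|\mathbf{m}|$ and $\#S_n=r$, and put
\[\beta_n=\sum_{f\in S_n}a_{m_1}(f)\cdots a_{m_d}(f).\]
This is an algebraic integer of $\qq(\chi_n)$. By the Ramanujan bound, its conjugates are bounded independently of $n$. By Lemma~\ref{lem-loxton}, there are $b$ and signs $c_i$ such that, for infinitely many $n$,
\[\beta_n=\sum_{i=1}^bc_i\zeta_{i,n}\]
with the $\zeta_{i,n}$ in the image of $\chi_n$. We only consider these $n$.

We next compute the complex conjugate of $\beta_n$. Let $f\in S_n$ have nebentypus $\psi\chi_n$, and let $f'$ be the newform attached to $f\otimes\psi^{-1}$. It is also the newform attached to $\bar f\otimes\chi_n$. The second description shows that $f'$ has the same level as $f$ away from $p_n$. The first shows that at $p_n$ it is an unramified twist of $f$, and that its nebentypus is $\psi^{-1}\chi_n$. So $f\mapsto f'$ is an involution of $S_n$, and $\overline{a_m(f)}=\chi_n(m)^{-1}a_m(f')$ for $m$ prime to $Np_n$. Hence
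\[\overline{\beta_n}=\chi_n(|\mathbf{m}|)^{-1}\beta_n.\]

Let $u\in U$ and let $n$ be large in terms of $u$. Applying $\sigma_u$, we find
\[\sum_ic_i\zeta_{i,n}^u=\sigma_u\beta_n,\qquad\sum_ic_i\zeta_{i,n}^{-u}=\chi_n(|\mathbf{m}|)^{-u}\sigma_u\beta_n.\]
Proposition~\ref{prop-descent}(2) gives $\iota_n\sigma_u\beta_n\equiv\iota_nt_{\mathbf{m}}(u)\pmod\mm$, and $\iota_n\chi_n(|\mathbf{m}|)\equiv|\mathbf{m}|^j\pmod\mm$. So for each $v\in V$ and all $n$ large in terms of $v$,
\begin{equation}\label{eq-modp}
\sum_ic_i\,\iota_n(\zeta_{i,n})^v\equiv\iota_nt_{\mathbf{m}}(v)\pmod\mm.
\end{equation}

Consider the ideal of $\Qb[X_1^{\pm1},\ldots,X_b^{\pm1}]$ generated by the elements $P_v=\sum_ic_iX_i^v-t_{\mathbf{m}}(v)$ for $v\in V$. If it were the unit ideal, there would be an identity $1=\sum_vQ_vP_v$ with finitely many terms. For large $n$, all the coefficients in this identity are integral under $\iota_n$. Evaluating at $(\zeta_{i,n})_i$ and using \eqref{eq-modp} would give $1\in\mm$. So the ideal is proper, and by the Nullstellensatz it has a zero $(x_1,\ldots,x_b)$.
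\end{proof}

\subsection{Continuity}

Let $p\nmid N$ be any odd prime and let $\iota:\Qb\to\Qb_p$ be any embedding. For $u\in U$ we put
\[R_\iota(u)=\{\rho_{\gamma,\iota}\mid\gamma\in G(u)\},\qquad R_\iota(-u)=\{\rho_{\gamma,\iota}\otimes\eps^{-ju}\mid\gamma\in G(u)\}.\]
For each $v\in V$, this is a set of $r$ pairwise non-isomorphic irreducible representations, all crystalline at $p$. We say that a sequence of representations \emph{converges} to $\rho$ if the traces of $\Frob_\ell$ converge to $\tr\rho(\Frob_\ell)$ for each $\ell\nmid Np$.

\begin{prop}\label{prop-cont}
Let $v_i\to v$ in $V$ and write $R_\iota(v)=\{\rho_1,\ldots,\rho_r\}$. We can write $R_\iota(v_i)=\{\rho_{i,1},\ldots,\rho_{i,r}\}$ in such a way that $\rho_{i,l}$ converges to $\rho_l$ for every $l$.
\end{prop}

\begin{proof}
Write $a_\ell(\rho)=\tr\rho(\Frob_\ell)$. If $\mathbf{m}=(\ell_1,\ldots,\ell_d)$ is a tuple of primes not dividing $Np$, then
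\[\sum_{\rho\in R_\iota(w)}a_{\ell_1}(\rho)\cdots a_{\ell_d}(\rho)=\iota t_{\mathbf{m}}(w)\qquad\text{for all }w\in V.\]
This function of $w$ takes values in $\Zb_p$. It is therefore continuous, by Proposition~\ref{prop-exact} and Lemma~\ref{lem-exp}(2). By linearity, the sum over $R_\iota(w)$ of any polynomial in the $a_\ell$ is continuous in $w$.

Choose a linear combination $T$ of finitely many $a_\ell$ which takes $r$ distinct values on $R_\iota(v)$. The power sums of the values of $T$ on $R_\iota(v_i)$ converge to those of its values on $R_\iota(v)$. By Newton's identities and the continuity of roots, we can number $R_\iota(v_i)$ so that $T(\rho_{i,l})\to T(\rho_l)$. For each $\ell\nmid Np$ and $0\leq d<r$, we also have
\[\sum_lT(\rho_{i,l})^da_\ell(\rho_{i,l})\longrightarrow\sum_lT(\rho_l)^da_\ell(\rho_l).\]
The Vandermonde matrices $(T(\rho_{i,l})^d)_{d,l}$ converge to an invertible matrix, so $a_\ell(\rho_{i,l})\to a_\ell(\rho_l)$.
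\end{proof}

We also need some control of the eigenvalues at $p$.

\begin{lem}\label{lem-units}
Assume that $p>r$. The number of $\gamma\in G(u)$ for which $\iota a_p(\gamma)$ is a unit is a locally constant function of $u\in U$.
\end{lem}

\begin{proof}
Apply Proposition~\ref{prop-exact} and Lemma~\ref{lem-exp}(1) to the tuples $(p,\ldots,p)$ of length at most $r$. We find that the first $r$ power sums of the $\iota a_p(\gamma)$ are locally constant modulo $\mm$. As $p>r$, the same holds for the polynomial $\prod_{\gamma\in G(u)}(X-\iota a_p(\gamma))$.
\end{proof}

\section{Complex multiplication}

We show that all the forms occurring in the sets $G(u)$ have CM. The two types require different arguments.

\subsection{Forms of type $0$}

\begin{prop}\label{prop-first}
If $u_0\in U$ and $(g,0)\in G(u_0)$, then $g$ has CM.
\end{prop}

\begin{proof}
Suppose that $g$ does not have CM, and put $\kappa=k+ju_0$. Fix one large value of $n$, and set $p=p_n$ and $\iota=\iota_n$. We may assume that $p>r$, that $p$ is good for $\kappa$, that $p$ is large enough for Proposition~\ref{prop-negative}, and that $G(u_0)$ is the image of \eqref{eq-inj} for this $n$. By Proposition~\ref{prop-descent}(1), all the forms occurring in $G(u_0)$ are $\iota$-ordinary. Let $\bg$ be the family through $g$, and write $\rho_\bg(\nu)$ for the Galois representation of $\bg_\nu$.

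We claim that $u_0$ has an open neighborhood $W\subseteq u_0+(p-1)\Zh$ such that
\begin{equation}\label{eq-family}
\rho_\bg(k+ju)\in R_\iota(u)\qquad\text{for all }u\in U\cap W.
\end{equation}
It suffices to take a sequence $u_i\to u_0$ in $U$ and to check this for $u=u_i$ with $i$ large. Match the elements of $G(u_i)$ with those of $G(u_0)$ by Proposition~\ref{prop-cont}. By \eqref{eq-HT} and Lemma~\ref{lem-sen}, matched elements have the same type for large $i$. So $G(u_i)$ and $G(u_0)$ have the same number $r_0$ of elements of type $0$.

If $\gamma$ has type $k-1$, then $a_p(\gamma)$ is divisible by $p$. Hence $\iota a_p(\gamma)$ is a unit for exactly $r_0$ elements of $G(u_0)$. By Lemma~\ref{lem-units}, the same is true of $G(u_i)$ for large $i$. All the elements of type $0$ of $G(u_i)$ are then $\iota$-ordinary.

In particular, this applies to the element $(g_i,0)$ matched with $(g,0)$. For large $i$, the weight $k+ju_i$ of $g_i$ is congruent to $\kappa$ modulo $p-1$. By Lemma~\ref{lem-hida}, the form $g_i$ lies in the family through some $g_i'\in\NN_\kappa$. Choose a finite set of primes $\ell\nmid Np$ at which the elements of $\NN_\kappa$ are distinguished modulo $\mm$. For these $\ell$ and large $i$,
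\[\iota a_\ell(g_i')\equiv\iota a_\ell(g_i)\equiv\iota a_\ell(g)\pmod\mm.\]
So $g_i'=g$, and the claim is proved.

By Lemma~\ref{lem-dense}, applied to $-u_0$, the set $(-U)\cap W$ is infinite. Let $v$ belong to it. By the same lemma, there is a sequence $u_i\to v$ in $U\cap W$. The weights $k+ju_i$ converge to $k+jv$, so $\rho_\bg(k+ju_i)$ converges to $\rho_\bg(k+jv)$. By \eqref{eq-family} and Proposition~\ref{prop-cont}, a subsequence also converges to an element of $R_\iota(v)$. This element is irreducible, so it is isomorphic to $\rho_\bg(k+jv)$.

Thus $\rho_\bg(k+jv)$ is crystalline at $p$ for infinitely many $v\in-U$. Since $k+jv<0$, this contradicts Proposition~\ref{prop-negative}.
\end{proof}

\subsection{Forms of type $k-1$}\label{sec-second}

Lemma~\ref{lem-units} says nothing about the ordinarity of forms of type $k-1$. We use instead that the symmetry $u\mapsto-u$ exchanges the two types.

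\begin{prop}\label{prop-second}
If $u\in U$ and $\gamma=(g,k-1)\in G(u)$, then $g$ has CM.
\end{prop}

\begin{proof}
Fix an odd prime $p\nmid N$ and an embedding $\iota:\Qb\to\Qb_p$. By Lemma~\ref{lem-dense}, there are $u_i\in U$ with $-u_i\to u$. By Proposition~\ref{prop-cont}, there are $\gamma_i=(g_i,s_i)\in G(u_i)$ such that $\rho_{\gamma_i,\iota}\otimes\eps^{-ju_i}$ converges to $\rho_{\gamma,\iota}$.

By \eqref{eq-HT}, if $s_i=k-1$ then $0$ is a Hodge--Tate weight of $\rho_{\gamma_i,\iota}\otimes\eps^{-ju_i}$. But $0$ is not a Hodge--Tate weight of $\rho_{\gamma,\iota}$. So Lemma~\ref{lem-sen} shows that $s_i=0$ for large $i$, and then $g_i$ has CM by Proposition~\ref{prop-first}.

The field of complex multiplication of $g_i$ is unramified outside $N$. Hence infinitely many $g_i$ have CM by the same imaginary quadratic field $K$. Passing to the limit, we get $a_\ell(g)=0$ for all $\ell\nmid Np$ which are inert in $K$. So $g$ has CM by $K$.
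\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-few}]
Fix $u\in U$. For large $n$, the map \eqref{eq-inj} sends $\sigma_uS_n$ into $G(u)$. By Propositions~\ref{prop-first}, \ref{prop-second} and \ref{prop-descent}(3), every form in $\sigma_uS_n$ has CM. The same is then true of $S_n$. This contradicts the assumption made at the beginning of Section~\ref{sec-limit}.
\end{proof}

\subsection{Proofs of the remaining statements}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Take $C$ as in Theorem~\ref{thm-few}, with $C\geq\max(N,1/\delta)$. That theorem gives $(1)\Rightarrow(3)$. The implication $(1)\Rightarrow(2)$ follows from Theorem~\ref{thm-BE} and the discussion preceding it.

Assume (2) and fix $\iota$. Suppose first that $\iota f$ lies in the image of $\theta^{k-1}$. We have $U_p\theta^{k-1}=p^{k-1}\theta^{k-1}U_p$, and overconvergent forms have bounded $q$-expansions. So $\iota f$ has slope $k-1$, and $f$ is split at $\iota$ by Theorem~\ref{thm-BE}. Suppose now that $\iota f$ is ordinary. Then $\iota\bar f$ has slope $k-1$, and by (2) it lies in the image of $\theta^{k-1}$. So $\bar f$ is split at $\iota$, and the same holds for its twist $f$. This proves $(2)\Rightarrow(1)$.

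Finally, assume that $f$ has CM by $K$, with quadratic character $\eta$. The local component of $f$ at $p$ is a principal series, and the ratio of its two characters is $\chi^{\pm1}$ on $\ZZ_p^\times$. This component is isomorphic to its twist by $\eta_p$. If $\eta_p\neq1$, the ratio must be $\eta_p$, so that $\chi^2=1$. This is impossible because $[\qq(\chi_0):\qq]\geq\delta p>1$. Hence $p$ splits in $K$. As $\rho_{f,\iota}$ is induced from a character of $G_K$, condition (1) follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro-density}]
For a character $\chi_0$ modulo $p$ of order $e$, put
\[D(p,\chi_0)=\log\frac{p-1}{\varphi(e)}=\log\frac{p-1}{e}+\log\frac{e}{\varphi(e)}\geq0.\]
A divisor $d$ of $p-1$ divides $(p-1)/e$ for a proportion $1/d$ of the characters. So the mean of the first term over $\chi_0$ is
\[A(p)=\sum_{\ell^i\mid p-1}\frac{\log\ell}{\ell^i},\]
where the sum is over prime powers. The second term is at most $\sum_{\ell\mid p-1}\log\frac{\ell}{\ell-1}\leq2A(p)$.

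Use the Brun--Titchmarsh inequality for $\ell^i\leq\sqrt x$, and the trivial bound $x/\ell^i$ for the number of primes $p\leq x$ with $\ell^i\mid p-1$ otherwise. This gives $\sum_{p\leq x}A(p)=O(x/\log x)$. The number of pairs $(p,\chi_0)$ with $p\leq x$ has order of magnitude $x^2/\log x$, so the mean of $D$ over these pairs is bounded independently of $x$.

For small $\delta$, the pairs with $\varphi(e)<\delta p$ therefore have upper density $O(1/\log(1/\delta))$. Theorem~\ref{thm-main} applies to all but finitely many of the other pairs. We conclude by letting $\delta$ tend to $0$.
\end{proof}

\end{document}
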